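\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\negl}{O(\lambda^{-\infty})}

\begin{document}
\title{The remainder in Weyl's law for polygons and polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet and Neumann counting functions of every polygon obey the two-term Weyl law with remainder $O(\la^{2/3}\log^2\la)$. Up to the logarithm this is Sierpi\'nski's bound in the Gauss circle problem, which is the case of the square. Nothing is assumed about the angles. For polyhedra in $\R^n$ the remainder is $O(\la^{n-4/3}\log^2\la)$. The same method shows that eigenfunctions of rational polygons, and their Cauchy data, are $O(\la^{1/3}\log^2\la)$ away from the vertices. We use the decomposition by loop length of Sogge and Zelditch, with a separate Tauberian time for each ray. The main new ingredient is a bound for the measure of almost periodic billiard trajectories which does not require counting them.
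\end{abstract}
\maketitle

\section{Introduction}

Let $P\subset\R^n$, $n\ge2$, be a \emph{polyhedron}, by which we mean a bounded connected Lipschitz domain whose boundary is a finite union of $(n-1)$-dimensional convex polytopes. It need not be convex. We study the problem
$$-\Delta\phi_j=\la_j^2\phi_j\ \text{ in }P,\qquad \phi_j|_{\partial P}=0\quad\text{or}\quad\partial_\nu\phi_j|_{\partial P}=0,$$
where $\{\phi_j\}$ is a real orthonormal basis and $0\le\la_1\le\la_2\le\cdots$. Throughout, the upper sign refers to Neumann and the lower sign to Dirichlet conditions. Let $N(\la)=\#\{j:\la_j\le\la\}$, let $v_n$ be the volume of the unit ball, and define $\mathcal R(\la)$ by
\begin{equation}\label{weyl}
N(\la)=\frac{v_n|P|}{(2\pi)^n}\la^n\pm\frac{v_{n-1}|\partial P|}{4(2\pi)^{n-1}}\la^{n-1}+\mathcal R(\la).
\end{equation}

For a square, estimating $\mathcal R(\la)$ is the Gauss circle problem. This article is about how much of the classical theory of that problem survives for an arbitrary polygon, where there is no lattice and waves are diffracted by the vertices.

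\subsection{Statement of results}

We first review the known estimates. The bound $\mathcal R(\la)=O(\la^{n-1})$ goes back to Bailey--Brownell \cite{BB} for polygons and to Fedosov \cite{Fe} for polyhedra. Ivrii's theorem \cite{I80} gives $o(\la^{n-1})$ for smooth domains whose periodic trajectories have measure zero, and Vassiliev \cite{Va} extended it to piecewise smooth boundaries, including polygons. See \cite{SV}, and \cite{Kr} for a recent survey. Frank and Larson \cite{FL} obtain a third term for polygons, but only for Riesz means of order greater than one.

The closest earlier result comes from Ivrii's long time analysis (see \cite{I98,I16}, and \cite{Vo} for closed manifolds). It gives $O(\la^{n-1-\delta})$, with some small $\delta>0$, for billiards of polynomial growth such as polyhedral ones. We know of no explicit value of $\delta$ for general polygons.

The plane domains for which we know the exponent $2/3$ to have been reached are those whose spectrum reduces to counting lattice points. They include the square \cite{Si} and the disc \cite{KF,CdV}. Our main result is that this exponent holds for every polygon.

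\begin{theorem}\label{main}
Let $P\subset\R^n$ be a polyhedron, with Dirichlet or Neumann boundary conditions. Then for $\la\ge2$,
$$|\mathcal R(\la)|\le C_P\,\la^{n-\frac43}\log^2\la .$$
In particular, every polygon satisfies
$$N(\la)=\frac{|P|}{4\pi}\la^2\pm\frac{|\partial P|}{4\pi}\la+O(\la^{\frac23}\log^2\la).$$
\end{theorem}

Subtracting \eqref{weyl} at two nearby values of $\la$ gives the following.

\begin{cor}
Uniformly for $0\le h\le1$,
$$N(\la+h)-N(\la)=\frac{nv_n|P|}{(2\pi)^n}\,\la^{n-1}h+O(\la^{n-\frac43}\log^2\la).$$
Hence the multiplicity of $\la_j$ is $O(\la_j^{n-4/3}\log^2\la_j)$, and $\la_{j+1}-\la_j=O(\la_j^{-1/3}\log^2\la_j)$.
\end{cor}

\subsection{Rational polygons have a power saving in sup norm away from the vertices}

On any polygon one has $\|\phi_j\|_\infty=O(\la_j^{1/2})$ \cite{BFM}. For smooth concave boundaries without self-focal points, Sogge and Zelditch \cite{SZ17} improved the corresponding bound for Cauchy data to $o(\la_j^{1/2})$. A polygon is \emph{rational} if the linear parts of the reflections in its sides generate a finite group. For such polygons we save a power.

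\begin{theorem}\label{sup}
Let $P$ be a rational polygon and $\delta>0$. For $\la\ge2$, and all $x\in\overline P$ at distance at least $\delta$ from the vertices,
$$\sum_{|\la_j-\la|\le\la^{-1/3}}\Big(|\phi_j(x)|^2+\la^{-2}|\nabla\phi_j(x)|^2\Big)\le C_{P,\delta}\,\la^{\frac23}\log^4\la .$$
In particular $\phi_j$, and the Cauchy data $(\phi_j,\la_j^{-1}\partial_\nu\phi_j)$ on the sides, are $O(\la_j^{1/3}\log^2\la_j)$ at such points.
\end{theorem}

\subsection{Sketch of the proofs}

Our starting point is the argument of \cite{SZ17}, which builds on \cite{SZ02}. There the directions at a boundary point are sorted by the length of their first loop. Directions without short loops are handled by a long time Tauberian argument. Looping and glancing directions are never propagated for long. They are controlled by the short time Weyl law and by their small measure.

We treat rays that pass close to an edge as \cite{SZ17} treats glancing rays, so no parametrix for diffracted waves is needed. Two changes produce the exponent in Theorem \ref{main}.

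First, we cut phase space into single wave packets, and give each ray $p$ its own Tauberian time $T_p$. Seeley \cite{Se} let the time depend on the point in the same way, and long non-looping tubes are the basis of the work of Canzani and Galkowski \cite{CG}. The scales are
\begin{equation}\label{scales}
L=\log\la,\qquad R=\la^{-1/3},\qquad w=R/L,\qquad T=\la w^2=\frac1{RL^2}.
\end{equation}
A Gaussian packet of width $w$ and frequency $\la$ keeps a radius $R$ while it travels a distance $T$. The \emph{lifetime} $T_p\le T$ is, roughly, the first time at which the ray comes within $R$ of an edge or almost closes up (Definition \ref{life}). The ray contributes $O(\la^{n-1}/T_p)$ to the remainder.

Second, we need the distribution of lifetimes with respect to Liouville measure $dp$.

\begin{prop}\label{lifeprop}
For $R\le t\le T$ we have $|\{p:T_p<t\}|\le CtRL$. Consequently $\int T_p^{-1}\,dp\le CRL^2$.
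\end{prop}

The difficulty lies with the rays that almost close up. For general polygons we have only Katok's subexponential bound \cite{Ka} on the number of families of periodic trajectories, so we do not count them. Instead we note that an almost periodic ray passes the edges at almost the same minimal distance during an early and a late stretch of its path. Turning the ray changes the late distance faster than the early one, so such ties are rare.

\subsection{Examples and a question}

Theorem \ref{main} applies to all triangles, including those with Liouville angles, and to all convex polytopes. For the square, exponential sums lower $2/3$ slightly \cite{Hu}, and the exponent cannot be less than $1/2$ \cite{Ha}. We do not claim that $2/3$ is optimal. It is the limit of the present method, because a typical packet reaches a vertex after a distance of about $\la^{1/3}$.

Our proof of Theorem \ref{sup} covers neither irrational polygons nor neighborhoods of the vertices. We ask whether every polygon satisfies $\|\phi_j\|_\infty=O(\la_j^{1/2-\epsilon})$ for some $\epsilon>0$.

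Below, $\la$ is large and constants depend only on $P$ (and on $\delta$ in Section \ref{supsec}). Errors $\negl$ are uniform in all other variables.

\section{Geodesics on the double of a polyhedron}

\subsection{The double}

Triangulate $\partial P$ by $(n-1)$-simplices $F$, and let $\Sigma$ be the union of their relative boundaries $\partial F$. For a polygon we take the $F$ to be the sides, so that $\Sigma$ is the set of vertices. Glue two copies of $\overline P$ along $\partial P$, give the result its length metric, and remove $\Sigma$. This produces an incomplete flat manifold $X$.

Let $\sigma$ be the isometry exchanging the two copies. We call its fixed set the \emph{mirror}. Let $d(x)$ and $b(x)$ be the distances from $x$ to $\Sigma$ and to the mirror. Both functions are $\sigma$-invariant and $1$-Lipschitz, and $b\le d$. Since $P$ is a Lipschitz domain, $d$ is comparable to the Euclidean distance to $\Sigma$.

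For distinct simplices $F,F'$ and $y\in\overline P$, Euclidean distances satisfy
$$\dist(y,\partial F)\le C\big(\dist(y,F)+\dist(y,F')\big).$$
This is trivial if $F\cap F'=\emptyset$. Otherwise it holds even with $F\cap F'\subset\partial F$ in place of $\partial F$, by Hoffman's error bound for linear inequalities \cite{Ho}. We draw two consequences.

First, a point within $r$ of $F$ and within $r'\ge r$ of $\Sigma$ is within $Cr'$ of $\partial F$. Therefore
\begin{equation}\label{vol}
|\{d\le r\}|\le Cr^2,\qquad|\{b\le r\}|\le Cr,\qquad|\{b\le r,\ d\le r'\}|\le Crr'\quad(r\le r'),
\end{equation}
and the part of the mirror where $d\le r$ has area $O(r)$.

Second, a ball of radius $c\,d(y)$ about $y$ meets at most one $F$. So there is $c_0\in(0,\frac12)$ such that $\exp_x$ maps $\{|z|<c_0d(x)\}$ onto a metric ball and preserves distances. We call this the \emph{chart at $x$}. If the mirror meets the chart, it does so in a hyperplane, and $\sigma$ acts there as the Euclidean reflection. Tangent vectors at points of one chart are compared by translation. We fix
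$$c_1=c_0/10,\qquad K=1000/c_0 .$$

\subsection{Tubes}

For a unit tangent vector $p=(x,\om)$ let $\gamma_p(s)=\exp_x(s\om)$. For an interval $I$ put
$$D_I(p)=\inf_{s\in I}d(\gamma_p(s)),$$
where $d(\gamma_p(s))=0$ once the geodesic has reached $\Sigma$.

By flatness, $\exp_y$ is a local isometry on $\{|z|<d(y)\}$, and $d\circ\exp_y$ is $1$-Lipschitz there. Let $e$ be the initial direction of a shortest path from $y$ to $\Sigma$. Then $d(\exp_y re)\to0$ as $r\uparrow d(y)$, and so
\begin{equation}\label{toward}
d(\exp_yz)\le|d(y)e-z|,\qquad|z|<d(y).
\end{equation}

Suppose that $D_{[0,\ell]}(p)\ge\rho>0$. Let $U\subset T_xX$ be the open $\rho$-neighborhood of the segment $[0,\ell]\om$. Using parallel transport along $\gamma_p$, consider the local isometries
$$s\om+z\mapsto\exp_{\gamma_p(s)}z,\qquad|z|<\rho,\quad 0\le s\le\ell.$$
They agree on overlaps. Indeed, the set of $s$ whose ball contains a given point is an interval, and the value at that point is locally constant in $s$. Since $U$ is convex, the resulting map is $\exp_x$. Thus
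\begin{equation}\label{tube}
\text{$\exp_x$ is a local isometry on $U$, and $d\circ\exp_x$ is $1$-Lipschitz on $U$.}
\end{equation}

\subsection{Returns and lifetimes}

\begin{defin}\label{life}
Let $p=(x,\om)$ with $d(x)\ge KR$, and let $a\in\{0,1\}$. We say that $p$ \emph{returns at time $\tau$} (with parity $a$) if
$$\dist(\gamma_p(\tau),\sigma^ax)\le2R\qquad\text{and}\qquad|\dot\gamma_p(\tau)-\sigma_*^a\om|\le R/T .$$
Let $X_1=\{d\ge2KR\}$. For $x\in X_1$, the \emph{lifetime} $T_p$ is the supremum of the $t\le T$ such that $D_{[0,t]}(p)\ge KR$ and $p$ does not return at any time in $[10R,t]$.
\end{defin}

In Proposition \ref{lifeprop}, $p$ ranges over the unit tangent vectors based in $X_1$.

\begin{lemma}\label{short}
If $p$ returns at a time $0\le\tau\le c_1d(x)$, then $\tau\le3R$. If moreover the parity is $1$, then $b(x)\le2R$.
\end{lemma}

\begin{proof}
We work in the chart at $x$. If $a=0$, then $\tau\le2R$. If $a=1$, then $\sigma x$ lies in the chart and equals $2b(x)\nu$, where $\nu$ is a unit normal to the mirror. The return conditions read
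$$|\tau\om-2b(x)\nu|\le2R,\qquad2|\om\cdot\nu|\le R/T\le\tfrac1{10}.$$
The component of the first inequality along the mirror gives $\tau\le3R$. Its normal component then gives $b(x)\le2R$.
\end{proof}

In particular $T_p\ge100R$ whenever $x\in X_1$.

\section{Almost periodic rays: Proof of Proposition \ref{lifeprop}}

\begin{lemma}\label{hit}
For all $t,\rho>0$ we have $|\{p:D_{[0,t]}(p)\le\rho\}|\le C\rho(t+\rho)$.
\end{lemma}

\begin{proof}
Let $s\le t$ be the first time at which $d(\gamma_p(s))\le\rho$, and let $i=\lfloor s/\rho\rfloor$. The geodesic flow for time $i\rho$ is defined at $p$ and carries it into $\{d\le2\rho\}$. The flow is injective and preserves measure where it is defined. There are at most $1+t/\rho$ values of $i$, so \eqref{vol} gives the claim.
\end{proof}

The next lemma is the main step. For $10R\le t\le T$, let $\mathcal L_t$ be the set of $p$ such that $D_{[0,20t]}(p)\ge KR$ and $p$ returns at some time in $[t,2t]$.

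\begin{lemma}\label{loops}
We have $|\mathcal L_t|\le CtRL$.
\end{lemma}

\begin{proof}
Write $D(p)=D_{[0,20t]}(p)$.

\emph{Step 1: the distance to $\Sigma$ is almost periodic.} Let $p\in\mathcal L_t$ return at time $\tau\in[t,2t]$ with parity $a$. In the chart at $x$, the geodesic $s\mapsto\sigma^a\gamma_p(\tau+s)$ starts at a point $y$ with $|y|\le2R$, in a direction $\eta$ with $|\eta-\om|\le R/T$. For $0\le s\le20t$ we have $|y+s\eta-s\om|\le22R<KR$. By \eqref{tube}, this geodesic equals $\exp_x(y+s\eta)$, and
$$|d(\gamma_p(s+\tau))-d(\gamma_p(s))|\le22R .$$
Let $I\subset[0,20t]$ be an interval of length at least $2t$. Any point of $[0,20t]$ can be moved into $I$ by at most $20$ steps of size $\tau$, without leaving $[0,20t]$. Hence
\begin{equation}\label{tie}
D(p)\le D_I(p)\le D(p)+C_1R,\qquad C_1=440 .
\end{equation}
Also $\tau\ge10R$, so Lemma \ref{short} gives
\begin{equation}\label{Dsmall}
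D(p)\le d(x)\le2t/c_1 .
\end{equation}

\emph{Step 2: turning the ray breaks the tie.} Fix $x$ and $\rho\in[KR,2t/c_1]$, and set
$$\Omega_x=\{\om:(x,\om)\in\mathcal L_t,\ \rho\le D(x,\om)\le2\rho\},\qquad V=\{k\om:\om\in\Omega_x,\ 1\le k\le2\}.$$
For $v=k\om\in V$ write $D(v)=D(x,\om)$, and let $f=d\circ\exp_x$. Choose $s_0\in[8t,10t]$ minimizing $f(sv)$ on that interval, and put $d_0=f(s_0v)$. By \eqref{tie},
$$\rho\le d_0\le D(v)+C_1R.$$
Let $e$ be a direction as in \eqref{toward} at the point $\exp_x(s_0v)$, transported back to $x$.

Fix a finite set $\mathcal U$ of unit vectors such that every unit vector $e$ has $u\cdot e\ge\frac34$ for some $u\in\mathcal U$. Let $V_u$ be the set of $v\in V$ for which some choice of $s_0$ and $e$ gives $u\cdot e\ge\frac34$. The sets $V_u$ are compact and cover $V$. We claim that
\begin{equation}\label{claim}
v\in V_u,\quad v'=v+ru\in V,\quad0<r\le\frac\rho{40t}\quad\Longrightarrow\quad r\le\frac{C_1R}t .
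\end{equation}

For $0\le s\le10t$ the point $sv'$ is within $\rho/4$ of $sv$, so \eqref{tube} applies. Put $z=s_0ru$, so that $8tr\le|z|\le d_0/4$. By \eqref{toward},
$$D(v')\le f(s_0v')\le|d_0e-z|\le d_0-e\cdot z+\frac{|z|^2}{2d_0}\le d_0-\frac{|z|}2\le D(v)+C_1R-4tr .$$
On the other hand, \eqref{tie} for $v'$ and the Lipschitz bound give
$$D(v')+C_1R\ge\min_{0\le s\le2t}f(sv')\ge D(v)-2tr .$$
Together these yield $2tr\le2C_1R$, which proves \eqref{claim}.

\emph{Step 3: integration.} Given $u$, tile $T_xX$ by cubes $Q$ of side $c\rho/t$ with one edge parallel to $u$. Since $\rho\le2t/c_1$, we may fix $c$ so that their diameter is at most $\min(\frac12,\frac\rho{40t})$. By \eqref{claim}, each line parallel to $u$ meets $V_u\cap Q$ in a set of diameter at most $C_1R/t$. Fubini's theorem gives
$$|V_u\cap Q|\le C(R/\rho)|Q| .$$

Suppose that $Q$ contains a point $v\in V$, and let $v'\in Q$. There is $s\le20t/|v|$ with $f(sv)\le2\rho$. By \eqref{tube} we then have $f(sv')\le3\rho$. Since $\frac12\le|v'|\le\frac52$, the direction $\om'$ of $v'$ satisfies $D_{[0,50t]}(x,\om')\le3\rho$. Summing over such cubes and over $u$, we obtain
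$$|\Omega_x|\le C|V|\le C\frac R\rho\,\big|\{\om':D_{[0,50t]}(x,\om')\le3\rho\}\big| .$$
By Lemma \ref{hit}, the integral of this over $x$ is at most $CR(t+\rho)\le CtR$. By \eqref{Dsmall}, it remains only to sum over $O(L)$ dyadic values of $\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lifeprop}]
Suppose that $T_p<t\le T$. Then either $D_{[0,20t]}(p)<KR$, or $p\in\mathcal L_{t'}$ for some $t'=2^i\cdot10R\le t$. Lemmas \ref{hit} and \ref{loops} give the first assertion. For the second, the rays with $T_p\ge T/2$ contribute $O(1/T)=O(RL^2)$. The others fall into $O(L)$ dyadic ranges of $T_p$, each contributing $O(RL)$.
\end{proof}

\section{Wave packets which avoid the edges}

\subsection{Propagation}

Identify the odd and even functions in $L^2(X)$ with two copies of $L^2(P)$. Let $H$ be the direct sum of the Dirichlet Laplacian on the first and the Neumann Laplacian on the second. Then $H$ is a self-adjoint extension of $-\Delta$ on $C_c^\infty(X)$, and it commutes with $\sigma$. From now on the $\phi_j$ are extended to $X$ with the appropriate parity and normalized in $L^2(X)$. They are smooth on $X$.

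Fix a radial $\chi\in C_c^\infty(\{|z|<1\})$ with $0\le\chi\le1$ and $\chi=1$ for $|z|\le\frac12$. Put
$$\psi^0(z)=(\pi w^2)^{-n/4}e^{-|z|^2/2w^2},\qquad\psi(z)=\frac{\chi(z/R)\psi^0(z)}{\|\chi(\cdot/R)\psi^0\|_2}.$$
Since $R/w=\log\la$, we have $\|\psi-\psi^0\|_2=\negl$. Moreover $w^{n/2}\psi(w\,\cdot)$ stays in a bounded set of Schwartz functions.

For $d(x)\ge KR$ and $\xi\in T_xX$, let $g_\xi(z)=e^{i\xi\cdot z}\psi(z)$. Let $g_{x,\xi}\in C_c^\infty(X)$ be the same function, viewed in the chart at $x$.

\begin{lemma}\label{propag}
Let $p=(x,\om)$ and $\xi=k\om$, with $\la/2\le k\le2\la$. Let $0\le s\le T/4\la$ and $\tau=2ks$, and assume $D_{[0,\tau]}(p)\ge KR$. Then $e^{-isH}g_{x,\xi}=u_s+\negl$ in $L^2(X)$, where $u_s$ is supported in $B(\gamma_p(\tau),R)$ and
$$u_s(\exp_xz)=\chi\Big(\frac{z-\tau\om}R\Big)\,e^{is\Delta}(e^{i\xi\cdot z}\psi^0)(z),\qquad|z-\tau\om|<R .$$
Here the cutoff changes the Euclidean solution by $\negl$ in $L^2(\R^n)$. If $p$ does not return at time $\tau$ with parity $a$, then
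\begin{equation}\label{noreturn}
\langle e^{-isH}g_{x,\xi},\sigma^ag_{x,\xi}\rangle=\negl .
\end{equation}
\end{lemma}

\begin{proof}
The Euclidean solution is a Gaussian with modulus
$$(\pi w_s^2)^{-n/4}e^{-|z-2s\xi|^2/2w_s^2},\qquad w_s^2=w^2+4s^2/w^2.$$
As $s\le w^2/4$, we have $w_s^2\le2w^2$. On $|z-2s\xi|\ge R/2$, the solution and its first derivatives therefore have $L^2$ norm $O(\la^Ce^{-cL^2})=\negl$.

By \eqref{tube}, $\exp_x$ is a local isometry near the segment $[0,\tau]\om$. It is injective on each ball of radius $2R$ centered on that segment, since such a ball maps into a chart. So $u_s$ is a smooth family in $C_c^\infty(X)$, with $(i\partial_s-H)u_s=\negl$ and $u_0=g_{x,\xi}+\negl$. Duhamel's formula proves the first assertion.

If $\dist(\gamma_p(\tau),\sigma^ax)>2R$, then $u_s$ and $\sigma^ag_{x,\xi}$ have disjoint supports. Otherwise both are supported in the chart at $\sigma^ax$. Up to $\negl$, their Fourier transforms in that chart have moduli $|\widehat{\psi^0}(\eta-k\dot\gamma_p(\tau))|$ and $|\widehat{\psi^0}(\eta-k\sigma_*^a\om)|$. Their inner product is thus at most
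\begin{equation}\label{overlap}
\exp\big(-w^2k^2|\dot\gamma_p(\tau)-\sigma^a_*\om|^2/4\big)+\negl .
\end{equation}
In the absence of a return, the exponential is at most $e^{-L^2/16}$, because $wkR/T\ge L/2$.
\end{proof}

\subsection{Comparison with the half-space}

Let $x\in X_1$. If $b(x)\le2R$, let $\sigma_x$ be the operator on $L^2(T_xX)$ given by the affine reflection which represents $\sigma$ in the chart. If $b(x)>2R$, let $\sigma_x=0$. In both cases
\begin{equation}\label{mass}
\langle g_{x,\xi},(1\pm\sigma)g_{x,\xi}\rangle=\langle g_\xi,(1\pm\sigma_x)g_\xi\rangle .
\end{equation}

\begin{lemma}\label{compare}
Let $p=(x,\om)$ with $x\in X_1$, and let $\xi=k\om$ with $\la/2\le k\le2\la$. For $|s|<T_p/4\la$,
$$\langle e^{-isH}g_{x,\xi},(1\pm\sigma)g_{x,\xi}\rangle=\langle e^{is\Delta}g_\xi,(1\pm\sigma_x)g_\xi\rangle+\negl .$$
\end{lemma}

\begin{proof}
Changing the sign of $s$ conjugates both inner products, so let $s\ge0$. Then $\tau=2ks<T_p$, and Lemma \ref{propag} applies.

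If $\tau\ge10R$, the left side is $\negl$ by \eqref{noreturn}. So is the right side, since $(1\pm\sigma_x)g_\xi$ is supported in $|z|\le5R$.

If $\tau<10R$, then $u_s$ is supported in the chart at $x$. The two sides then agree term by term up to $\negl$, except possibly for the term involving $\sigma$ when $b(x)>2R$. In that case Lemma \ref{short} excludes a return of parity $1$, and the term is $\negl$ by \eqref{noreturn}.
\end{proof}

\section{Weyl laws along single rays: Proof of Theorem \ref{main}}

\subsection{The Tauberian step}

Let $E_\mu=\mathbf 1_{(-\infty,\mu]}(H)$, and let $E^0_\mu$ be the corresponding projection for $-\Delta$ on $T_xX$. For $x\in X_1$ put
\begin{align*}
m_{x,\xi}(\mu)&=\tfrac12\langle E_\mu g_{x,\xi},(1\pm\sigma)g_{x,\xi}\rangle=\sum_{\la_j^2\le\mu}|\langle\phi_j,g_{x,\xi}\rangle|^2,\\
m^0_{x,\xi}(\mu)&=\tfrac12\langle E^0_\mu g_\xi,(1\pm\sigma_x)g_\xi\rangle .
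\end{align*}
Both functions are non-decreasing, and by \eqref{mass} they have the same limit as $\mu\to\infty$.

\begin{lemma}\label{ray}
For $p=(x,\om)$ with $x\in X_1$,
$$\Big|\int_0^\infty\big(m_{x,k\om}(\la^2)-m^0_{x,k\om}(\la^2)\big)k^{n-1}\,dk\Big|\le\frac{C\la^{n-1}}{T_p}.$$
\end{lemma}

\begin{proof}
We first dispose of $k\notin[\la/2,2\la]$. Since $g_{x,\xi}\in C_c^\infty(X)$, for every $M$ we have
$$\|(H-k^2)^Mg_{x,\xi}\|=\|(\Delta+2i\xi\cdot\nabla)^M\psi\|\le C_M(w^{-2}+k/w)^M .$$
Hence $\|E_{\la^2}g_{x,\xi}\|\le C_M(kw)^{-M}$ for $k\ge2\la$, and $\|(1-E_{\la^2})g_{x,\xi}\|\le C_M(\la w)^{-M}$ for $k\le\la/2$. The same bounds hold for $E^0_{\la^2}g_\xi$. As $\la w\ge\la^{1/2}$, these values of $k$ contribute $\negl$, by \eqref{mass}.

Now let $F(\mu)$ and $G(\mu)$ be the integrals of $m_{x,k\om}(\mu)$ and $m^0_{x,k\om}(\mu)$ against $k^{n-1}dk$ over $[\la/2,2\la]$. We claim that
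\begin{equation}\label{density}
|G'(\mu)|\le C\la^{n-2}.
\end{equation}
The linear part of a reflection preserves spheres, so the Cauchy--Schwarz inequality gives
$$|G'(\mu)|\le\frac{C\la^{n-1}}{\sqrt\mu}\int_{|\eta|=\sqrt\mu}\int_{\la/2}^{2\la}|\hat\psi(\eta-k\om)|^2\,dk\,dS(\eta),\qquad\mu>0 .$$
The inner integral is at most $C_Mw^{n-1}(1+w\dist(\eta,J))^{-M}$, where $J$ is the segment $[\la/2,2\la]\om$. On the sphere, $|\eta-\sqrt\mu\,\om|\le2\dist(\eta,J)$. So the double integral is bounded, which proves \eqref{density} for $\sqrt\mu\ge\la/4$. For $\sqrt\mu<\la/4$ we have $\dist(\eta,J)\ge\la/4$, and the right side is $\mu^{(n-2)/2}\negl$. This proves the claim.

Put $S=T_p/4\la$ and $h(s)=\int e^{-is\mu}\,d(F-G)(\mu)$. By Lemma \ref{compare}, $h(s)=\negl$ for $|s|<S$. Also $h(0)=0$, and $|h'|\le C\la^{n+2}$ by the moment bound with $M=1$. Therefore
$$\int_{-S}^S|h(s)|\,\frac{ds}{|s|}=\negl.$$
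Theorem \ref{esseen} and \eqref{density} now give $|F(\la^2)-G(\la^2)|\le C\la^{n-2}/S$.
\end{proof}

\subsection{Summation over rays}

We use the standard resolution of the identity by coherent states. Let $\psi_x=g_{x,0}$, and put
$$e_\la(y)=\sum_{\la_j\le\la}\phi_j(y)^2,\qquad\theta(y)=\int_{X_1}\psi_x(y)^2dx,\qquad\theta_1(y)=\int_{X_1\cap\{b\le2R\}}\psi_x(y)^2dx .$$
The number $\psi_x(y)$ depends only on $\dist(x,y)$. Hence $0\le\theta_1\le\theta\le1$. Moreover $\theta=1$ where $d\ge(2K+1)R$, and $\theta_1=1$ where in addition $b\le R$. By Plancherel's theorem,
$$(2\pi)^{-n}\int_{X_1}\int m_{x,\xi}(\la^2)\,d\xi\,dx=\int_X\theta\,e_\la .$$

Let $\kappa(|z-z'|)$ be the kernel of $E^0_{\la^2}$, so that $\kappa(|z|)=(2\pi)^{-n}\int_{|\eta|\le\la}e^{iz\cdot\eta}d\eta$. The Bessel function bound and Fourier inversion give
\begin{equation}\label{kappa}
|\kappa(r)|\le\frac{C\la^n}{(1+\la r)^{3/2}},\qquad\int_0^\infty\kappa(2r)\,dr=\frac{v_{n-1}\la^{n-1}}{4(2\pi)^{n-1}} .
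\end{equation}
When $\sigma_x\ne0$, the kernel of $\sigma_xE^0_{\la^2}$ equals $\kappa(2b)$ on the diagonal over the support of $\psi$. Fourier inversion in $\xi$ therefore gives
$$(2\pi)^{-n}\int_{X_1}\int m^0_{x,\xi}(\la^2)\,d\xi\,dx=\frac{\kappa(0)}2\int_X\theta\ \pm\ \frac12\int_X\theta_1\,\kappa(2b).$$
By Lemma \ref{ray} and Proposition \ref{lifeprop}, it follows that
\begin{equation}\label{bulk}
\int_X\theta\,e_\la=\frac{\kappa(0)}2\int_X\theta\ \pm\ \frac12\int_X\theta_1\,\kappa(2b)+O(\la^{n-1}RL^2).
\end{equation}

\subsection{Completion of the proof of Theorem \ref{main}}

The function $1-\theta$ is supported in $\{d\le(2K+1)R\}$. There we use only the short time Weyl law, Theorem \ref{local}. In our normalization it reads
$$|e_\la-\tfrac12\kappa(0)|\le C\min(\la^n,\la^{n-1}/b).$$
A dyadic decomposition in $b$, together with \eqref{vol}, gives
\begin{equation}\label{edge}
\int_X(1-\theta)\,e_\la=\frac{\kappa(0)}2\int_X(1-\theta)+O(\la^{n-1}RL).
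\end{equation}

It remains to evaluate the second term in \eqref{bulk}. Let $Y$ be the part of the mirror where $d\ge(2K+2)R$. Its area is $|\partial P|+O(R)$. Let $A$ be the two-sided normal slab of half-thickness $R$ over $Y$. It is embedded, and $\theta_1=1$ on it. The complement of $A$ is contained in
$$\{b>R\}\cup\{b\le R,\ d\le(2K+3)R\}.$$
By \eqref{vol} and \eqref{kappa}, the integrals of $|\kappa(2b)|$ over these two sets are $O(\la^{n-1}(\la R)^{-1/2})$ and $O(\la^{n-1}R)$. Note that $(\la R)^{-1/2}=R$. Thus
\begin{align*}
\frac12\int_X\theta_1\,\kappa(2b)&=|Y|\int_0^R\kappa(2r)\,dr+O(\la^{n-1}R)\\
&=\frac{v_{n-1}|\partial P|}{4(2\pi)^{n-1}}\la^{n-1}+O(\la^{n-1}R).
\end{align*}
Finally, $N(\la)=\int_Xe_\la$, $|X|=2|P|$ and $\kappa(0)=(2\pi)^{-n}v_n\la^n$. Adding \eqref{bulk} and \eqref{edge}, we obtain $\mathcal R(\la)=O(\la^{n-1}RL^2)$. By \eqref{scales} this is Theorem \ref{main}. \qed

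\section{Sup norm bounds for rational polygons: Proof of Theorem \ref{sup}}\label{supsec}

Let $P$ be a rational polygon, fix $x\in X$ with $d(x)\ge\delta$, and put $r_0=c_0\delta/2$. We can no longer average over $x$, and all loops at $x$ matter, whatever their final direction. For a unit vector $\om$, let $t_\om$ be the first time $s\ge r_0$ at which $\gamma_{(x,\om)}(s)$ is within $KR$ of $\Sigma\cup\{x\}$. If this does not happen before time $T$, let $t_\om=T$. For large $\la$ we have $t_\om>r_0$.

\subsection{Loops at a fixed point}

We use Masur's quadratic bound \cite{Ma}, in the uniform form due to Vorobets \cite{Vor}. Consider a compact translation surface with a finite nonempty set of marked points containing all cone points. A \emph{saddle connection} is a geodesic segment which joins marked points and has none in its interior. Let $\ell_0$ be the length of the shortest one. Then there are at most $C(t/\ell_0)^2$ saddle connections of length at most $t$, where $C$ depends only on the total angle at the marked points.

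\begin{lemma}\label{count}
For $r_0\le t\le T$ we have $|\{\om:t_\om<t\}|\le CtR$.
\end{lemma}

\begin{proof}
The linear holonomy of $X$ is finite, so a finite cover of $X$ completes to a translation surface \cite{ZK}. Mark the points lying over $\Sigma\cup\{x\}$. Their total angle does not depend on $x$, and $\ell_0\ge c\delta$. Hence there are at most $Ct^2$ geodesic segments of length at most $t$ from $x$ to $\Sigma\cup\{x\}$ which avoid this set in between. Each has length at least $r_0$.

Suppose that $t_\om<t$, and let $U$ be the tube of radius $KR$ about $[0,t_\om]\om$. By \eqref{tube}, $\exp_x$ is defined on $U$. By the definition of $t_\om$ and the injectivity of the chart, no point of $U\setminus\{0\}$ is mapped to $x$. There is also a point $z$ with $|z-t_\om\om|=KR$ at which $\exp_x$ tends to a point of $\Sigma\cup\{x\}$.

Since $U$ is convex, $[0,z]$ gives one of the segments just counted. Its length $\ell$ is at most $2t$, and its direction is within $CR/\ell$ of $\om$. Summing $CR/\ell$ over these segments, dyadically in $\ell$, gives $CtR$.
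\end{proof}

For $t=2^ir_0\le T$, let $\Theta_t=\{\om:t\le t_\om<2t\}$. These $O(L)$ sets partition the circle, and Lemma \ref{count} gives
\begin{equation}\label{sumtheta}
\sum_t|\Theta_t|/t\le C(RL+1/T)\le CRL^2 .
\end{equation}

\subsection{Smoothed Weyl sums}

Write $\om=(\cos\alpha,\sin\alpha)$. For $m\in\{0,1,-1\}$ put
$$G_t=\int_{\Theta_t}e^{im\alpha}g_{x,\la\om}\,d\alpha .$$
As in \eqref{overlap},
$$|\langle g_{x,\la\om},g_{x,\la\om'}\rangle|\le e^{-w^2\la^2|\om-\om'|^2/4}+\negl.$$
Therefore $\|G_t\|^2\le C|\Theta_t|/(\la w)+\negl$.

Let $S=t/4\la$. If $R/\la<s\le S$ and $\om\in\Theta_t$, then $\gamma_{(x,\om)}(2\la s)$ is more than $2R$ away from $x$. By Lemma \ref{propag}, $\langle e^{-isH}G_t,G_t\rangle=\negl$ for $R/\la<|s|\le S$. For $|s|\le R/\la$ we use the bound $\|G_t\|^2$.

If $|\la_j-\la|\le1/T$, then $S|\la_j^2-\la^2|\le1$. Positivity of the Fej\'er kernel now gives
\begin{align}
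\sum_{|\la_j-\la|\le1/T}|\langle\phi_j,G_t\rangle|^2&\le\frac CS\int_{-S}^S\Big(1-\frac{|s|}S\Big)e^{is\la^2}\langle e^{-isH}G_t,G_t\rangle\,ds\notag\\
&\le\frac{CR}t\|G_t\|^2+\negl\le\frac{CL|\Theta_t|}{\la t}+\negl .\label{fejer}
\end{align}

\subsection{Completion of the proof of Theorem \ref{sup}}

In polar coordinates $(r,\vartheta)$ in the chart at $x$, expand
$$\phi_j=\sum_{m\in\mathbb Z}c_{j,m}J_{|m|}(\la_jr)e^{im\vartheta}.$$
Then $\phi_j(x)=c_{j,0}$ and $|\nabla\phi_j(x)|^2=\frac12\la_j^2(|c_{j,1}|^2+|c_{j,-1}|^2)$.

Fix $m\in\{0,1,-1\}$ again, and let $G=\sum_tG_t$. Then
$$G=2\pi i^{|m|}\psi(r)J_{|m|}(\la r)e^{im\vartheta},$$
and so
$$|\langle\phi_j,G\rangle|=4\pi^2|c_{j,m}|\,\Big|\int_0^\infty\psi(r)J_{|m|}(\la r)J_{|m|}(\la_jr)\,r\,dr\Big| .$$
For $\la_j=\la$ the integral is at least $c/\la$. Indeed, $\psi\ge c/w$ on $[0,w]$, $\la w\to\infty$, and $\int_0^\rho J_{|m|}(y)^2y\,dy\sim\rho/\pi$. Since $J_{|m|}(y)$ and $J_{|m|}'(y)$ are $O(y^{-1/2})$, the integral changes by only $O(w/\la)$ when $|\la_j-\la|\le1$. Thus $|c_{j,m}|\le C\la|\langle\phi_j,G\rangle|$ for these $j$.

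We apply the Cauchy--Schwarz inequality in $t$, and then \eqref{fejer} and \eqref{sumtheta}:
$$\sum_{|\la_j-\la|\le1/T}|c_{j,m}|^2\le C\la^2L\sum_t\frac{L|\Theta_t|}{\la t}+\negl\le C\la RL^4 .$$
Since $1/T\ge\la^{-1/3}$ and $\la R=\la^{2/3}$, this proves Theorem \ref{sup}. \qed

\section{Appendix on Tauberian theorems}

We have used two known results. The first is Esseen's smoothing inequality \cite[Chapter V]{Pe}. It is usually stated for differentiable $G$, and the Lipschitz case follows by mollifying both functions.

\begin{theorem}\label{esseen}
Let $F,G$ be bounded non-decreasing functions on $\R$ with the same limits at $\pm\infty$. Suppose that $G$ is Lipschitz with constant $M$. Let $h(s)=\int e^{-is\mu}\,d(F-G)(\mu)$. There is an absolute constant $C$ such that, for every $S>0$,
$$\sup_\mu|F(\mu)-G(\mu)|\le C\Big(\int_{-S}^S\frac{|h(s)|}{|s|}\,ds+\frac MS\Big).$$
\end{theorem}

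The second is the pointwise Weyl law with a remainder depending on the distance to the boundary. In this form it is \cite[Theorem 2.1, Propositions 2.2 and 2.3]{FL}; see also \cite{Se}.

\begin{theorem}\label{local}
Let $P\subset\R^n$ be a bounded Lipschitz domain, and let $\{\phi_j\}$ be an orthonormal basis of $L^2(P)$ consisting of Dirichlet or of Neumann eigenfunctions. For $\la\ge1$ and $y\in P$,
$$\Big|\sum_{\la_j\le\la}|\phi_j(y)|^2-\frac{v_n\la^n}{(2\pi)^n}\Big|\le C_P\min\Big(\la^n,\frac{\la^{n-1}}{\dist(y,\partial P)}\Big).$$
\end{theorem}

\end{document}
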